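\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Nil}{\mathfrak{N}}
\newcommand{\Sol}{\mathfrak{S}}
\newcommand{\V}{\mathfrak{V}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\title{Nilpotent models of homotopy $n$-types}
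\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stable homotopy $n$-type can be presented by simplicial groups, and so by a
Picard $n$-category whose product is strictly associative and has strict
inverses. We determine how close to commutative these groups can be. Let $a(n)$
count the integers between $1$ and $n$ that are congruent to $1$, $2$, $3$ or
$7$ modulo $8$. Every stable $n$-type has a model of nilpotency class at most $c$
if and only if $c\geq 2^{a(n)}$, and the truncated sphere spectrum is the extreme
case. We also find the exact class at which nilpotent models satisfy the Stable
Homotopy Hypothesis. We then show that the least class which suffices for all
simply connected $n$-types is $2^{n/2+o(n)}$, where Curtis's theorem gives
$2^{n-2}$. The proof includes a connectivity theorem for the lower central series
of free polynilpotent simplicial groups.
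\end{abstract}

\maketitle

\section{Introduction}

An algebraic model for homotopy types becomes easier to use with each equation it
satisfies, and each new equation may discard some of the types one wants to
describe. Simplicial groups describe all connected homotopy types \cite{Kan58}.
Once the commutative law is imposed, only products of Eilenberg--Mac\,Lane spaces
remain. The same tension is present in stable homotopy theory, where the models
are the categorical versions of abelian groups called Picard $n$-categories.

Gurski, Johnson, Osorno and Stephan \cite{GJOS17} showed that strictness already
has a cost for $n=2$: no Picard $2$-category that is both strict and skeletal
models the $2$-truncation of the sphere spectrum. They read this as a lower bound
on the complexity of a model. They also asked which simplifications, strict
inverses among them, can be made in general without a loss of homotopy types.

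We study this question in all dimensions. We require a strict group structure, and
measure the complexity of a model by its nilpotency class or its derived length.
There are three results. The first gives the exact complexity of stable $n$-types.
The second says exactly when nilpotent models also recover the maps and homotopies
between stable $n$-types. The third gives the rate of growth of the complexity of
arbitrary simply connected $n$-types.

\subsection{Background and motivation}

A \emph{stable $n$-type} is a spectrum whose homotopy groups lie in degrees
$0,\dots,n$. The Stable Homotopy Hypothesis asserts that these have the same
homotopy theory as Picard $n$-categories. It is proved for $n=1$ in \cite{JO12},
for $n=2$ in \cite{GJO19}, and for all $n$ in the Tamsamani model in
\cite{MOPSV22}. A proof of the unstable hypothesis for Grothendieck's
$\infty$-groupoids has been announced in \cite{OAI26}. Results of this kind show
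that a sufficiently weak structure loses nothing. They leave open how many
equations can be added to it.

In low dimensions the answer is classical. Stable $0$-types are abelian groups.
Stable $1$-types are modeled by stable quadratic modules, which are built from
nilpotent groups of class $2$ \cite{Bau91,MT07}. In higher dimensions the basic
result is Curtis's theorem on the lower central series \cite{Cur65}. It implies
that every stable $n$-type has a model of class $2^n$, and that every simply
connected $n$-type has a model of class $2^{n-2}$.

\subsection{Stable types}

A \emph{model of class $c$} for a spectrum is an $\Omega$-spectrum of simplicial
groups, all nilpotent of class at most $c$, with that underlying homotopy type
(Definition~\ref{defn:model}). Models of derived length $\ell$ are defined in the
same way. Put
\[
a(n)=\#\{\,1\leq i\leq n \;:\; i\equiv 1,2,3,7 \pmod 8\,\}.
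\]

\begin{thm}[Theorem~\ref{thm:stable}]\label{intro:stable}
Every stable $n$-type has a model of class $c$ if and only if $c\geq 2^{a(n)}$.
Every stable $n$-type has a model of derived length $\ell$ if and only if
$\ell\geq a(n)+1$. Below these bounds, the $n$-truncation of the sphere spectrum
has no model.
\end{thm}

The first values are as follows. The class is multiplied by $16$ whenever $n$
increases by $8$.
\[
\begin{array}{c|cccccccccccc}
n&0&1&2&3&4&5&6&7&8&9&10&11\\ \hline
2^{a(n)}&1&2&4&8&8&8&8&16&16&32&64&128
\end{array}
\]
The models can be chosen functorially. Recovering the whole homotopy theory takes
a much larger class.

\begin{thm}[Theorem~\ref{thm:shh}]
The homotopy theory of models of class $c$ of stable $n$-types is equivalent, by
the forgetful functor, to that of stable $n$-types if and only if $c\geq 2^n$ when
$n\leq 3$, and if and only if $c\geq 2^{n-1}$ when $n\geq 4$.
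\end{thm}

For $n=2$ both thresholds equal $4$. The obstruction to class $3$ is $\eta^2$,
the element that also rules out a strict skeletal model of the sphere
(Corollary~\ref{cor:picard}).

\subsection{Simply connected types}

Let $c(n)$ be the least $c$ such that every simply connected $n$-type is the
classifying space of a simplicial group of class at most $c$. Define $\ell(n)$
likewise for derived length.

\begin{thm}[Theorem~\ref{thm:unstable}]\label{intro:unstable}
There is a constant $\kappa$ such that, for all $n\geq2$,
\[
2^{\,n/2-\kappa}\leq c(n)\leq 2^{\,n/2}(2n+2)^{\log_2 n},
\qquad
\tfrac n2-\kappa\leq \ell(n)\leq \tfrac n2+2\log_2 n .
\]
\end{thm}

Thus the true rate of growth is the square root of Curtis's bound. We do not
determine $c(n)$ exactly, and we do not know whether the subexponential factor is
needed.

\subsection{Relation to earlier work}

The stable results rest on three classical inputs. Schwede \cite{Sch01} attaches a
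ring spectrum to any pointed algebraic theory, including the theory of nilpotent
groups of a given class. Bousfield, Curtis, Kan, Quillen, Rector and Schlesinger
\cite{BCKQRS} identify the mod $p$ lower central series with an Adams resolution.
The function $a(n)$ is Adams's vanishing line \cite{Ada66a}, which is attained by
his periodic families \cite{Ada66b}.

Mathew \cite{Mat16} used vanishing lines to bound the orders of $k$-invariants,
and his is the closest use of them that we know. A vanishing line gives a
splitting of spectra, which is not yet a model. The additional point here is that
the splitting can be made multiplicative.

Theorem~\ref{intro:unstable} also needs a way to replace an extension of nilpotent
groups by a nilpotent group without changing its $n$-type. This is
Theorem~\ref{thm:poly}. Its underlying algebra goes back to Magnus and to
Shmel'kin \cite{Shm64}.

All of our laws hold strictly. For nilpotence up to coherent homotopy see
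Biedermann and Dwyer \cite{BD10}; in that sense every infinite loop space has
class one.

\subsection*{Outline}
Section~\ref{sec:models} defines models and states the results we quote about
the lower central series. Section~\ref{sec:stable} proves the stable theorems and
applies them to Picard $2$-categories. Section~\ref{sec:unstable} treats simply
connected spaces, assuming Theorem~\ref{thm:poly}. That theorem is proved in
Section~\ref{sec:poly}.

\section{Simplicial groups and their spectra}\label{sec:models}

This section fixes notation and translates the existence of stable models into a
question about one ring spectrum.

\subsection{Varieties and models}

\begin{notn}
We write $\gamma_rG$ for the lower central series of a group $G$, with
$\gamma_1G=G$, and $G^{(\ell)}$ for the derived series, with $G^{(0)}=G$. Recall
that $G^{(\ell)}\subseteq\gamma_{2^\ell}G$. For $c,\ell\geq1$, let $\Nil_c$ be the
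variety of groups with $\gamma_{c+1}G=1$, and $\Sol_\ell$ the variety with
$G^{(\ell)}=1$. The product variety $\Nil_b\V$ consists of the groups having a
normal subgroup in $\Nil_b$ with quotient in $\V$.

The free Lie ring on a free abelian group $V$ is $L(V)=\bigoplus_iL_i(V)$. For a
free group $F$, the Magnus--Witt theorem gives
$\gamma_iF/\gamma_{i+1}F\cong L_i(F_{\ab})$.

For a real number $k$, a simplicial group or a spectrum is \emph{$k$-connective}
if $\pi_i=0$ for $i<k$. A simplicial group is \emph{reduced} if it is trivial in
degree $0$.
\end{notn}

The simplicial objects in a variety $\V$ form a combinatorial simplicial model
category, with weak equivalences and fibrations detected on simplicial sets
\cite[II.4]{Qui67}. Let $\cG(\V)$ be the associated $\infty$-category. Since $\V$
is closed under products and subgroups, the loop group $\Omega G$, the mapping
groups $\Map(Y,G)$ and the coskeleta of a simplicial $\V$-group $G$ are again
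simplicial $\V$-groups. By attaching cells of positive dimension, one can replace
any connected simplicial $\V$-group by a weakly equivalent one that is reduced and
degreewise free in $\V$.

\begin{defn}\label{defn:model}
A \emph{$\V$-model} of a pointed connected space $X$ is a simplicial $\V$-group
$G$ with $BG\simeq X$.

A \emph{$\V$-model} of a spectrum $X$ is a sequence of simplicial $\V$-groups
$G_m$, $m\geq 0$, with homomorphisms $G_m\to\Omega G_{m+1}$ that are weak
equivalences, whose underlying $\Omega$-spectrum is equivalent to $X$.

We write $\Sp^n_0$ for the $\infty$-category of stable $n$-types, and $\Pic^n(\V)$
for the $\infty$-category of spectrum objects in $\cG(\V)$ whose underlying
spectrum lies in $\Sp^n_0$.
\end{defn}

\begin{rmk}
In a model of a stable $n$-type, $G_0$ is an $n$-groupoid with a strictly
associative, unital and invertible product, and the deloopings $G_m$ encode its
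symmetry. A single $G_m$ with $m\geq n+1$ determines the stable type. After
passing to a subgroup and then to a quotient, its Moore complex is concentrated in
degrees $m,\dots,m+n$. So a model amounts to a complex of $n+1$ groups in $\V$ with
additional structure.
\end{rmk}

\begin{thm}[Curtis \cite{Cur65}]\label{thm:curtis}
If a degreewise free simplicial group $G$ is $k$-connective for an integer
$k\geq1$, then $\gamma_rG$ is $(k+\lceil\log_2r\rceil)$-connective.
\end{thm}

\subsection{The ring spectrum of a nilpotent variety}

Let $F$ be the functor taking a pointed set to the free group on it, with the
basepoint set equal to $1$. A subquotient $\Phi$ of $F$, applied degreewise to the
simplicial spheres, gives a connective spectrum $\Phi^s=\{\Phi(S^m)\}_m$. Short
exact sequences of such functors give cofiber sequences. Since
$F(S^m)\simeq\Omega S^{m+1}$, the spectrum $F^s$ is the sphere spectrum $\Sph$.
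Put $J_c=(\gamma_{c+1}F)^s$ and $N_c=(F/\gamma_{c+1}F)^s$, so that there is a
cofiber sequence
\begin{equation}\label{eq:cofiber}
J_c\longrightarrow\Sph\longrightarrow N_c .
\end{equation}
By Theorem~\ref{thm:curtis}, $J_c$ is $(\lfloor\log_2c\rfloor+1)$-connective.

\begin{thm}[Schwede {\cite[Theorem 4.4]{Sch01}}]\label{thm:schwede}
The spectrum $N_c$ is an associative ring spectrum whose unit is the second map in
\eqref{eq:cofiber}. Connective $N_c$-modules are equivalent to connective spectrum
objects in $\cG(\Nil_c)$, compatibly with underlying spectra.
\end{thm}

For a prime $p$, let $D_rG$ be the subgroup generated by the elements $x^{p^e}$
with $x\in\gamma_iG$ and $ip^e\geq r$. It contains $\gamma_rG$.

\begin{thm}[\cite{BCKQRS}]\label{thm:six}
The map $(D_{r+1}F)^s\to(D_rF)^s$ is an equivalence unless $r$ is a power of $p$.
The tower $\{(D_{p^j}F)^s\}_{j\geq0}$ is a mod $p$ Adams resolution of $\Sph$. In
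particular, its maps are zero in mod $p$ cohomology.
\end{thm}

\section{Stable homotopy theory of nilpotent models}\label{sec:stable}

We first find maps of spheres that every solvable simplicial group of small
derived length must kill. We then show that nothing else obstructs a model. We
shall often use the inequalities
\begin{equation}\label{eq:a}
n/2\leq a(n)\leq (n+3)/2,
\end{equation}
which can be checked on one period.

\subsection{Ghosts and lower bounds}

\begin{defn}
A map of spectra $Y'\to Y$ is a \emph{ghost} if its composite with
$Y\to H\Z\wedge Y$ is null. A map of pointed spaces is a ghost if its suspension
spectrum is one.
\end{defn}

The name is borrowed from \cite{Chr98}. A ghost is zero on reduced cohomology with
any coefficients. Suspensions of ghosts are ghosts, and so is the composite of a
ghost with any map.

\begin{lem}\label{lem:ghost}
Let $Y_\ell\to\dots\to Y_0$ be ghosts between pointed finite complexes, and let
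$G$ be a simplicial group. For any pointed map $Y_0\to G$, the composite
$Y_\ell\to G$ lifts to $G^{(\ell)}$ up to homotopy.
\end{lem}
\begin{proof}
Suppose that $Y_i\to G$ has been lifted to $G^{(i)}$. The quotient
$G^{(i)}/G^{(i+1)}$ is a simplicial abelian group, and hence is equivalent to a
product of Eilenberg--Mac\,Lane spaces. So the composite
$Y_{i+1}\to Y_i\to G^{(i)}/G^{(i+1)}$ is null. The quotient map is a fibration
with fiber $G^{(i+1)}$, and this gives the next lift.
\end{proof}

Let $\Sph/2$ be the Moore spectrum, with inclusion $i\colon\Sph\to\Sph/2$ and
projection $q\colon \Sph/2\to\Sigma\Sph$. Let
$\bar\eta\colon\Sigma\Sph/2\to\Sph$ extend the Hopf map $\eta$. There is a self-map
$A=v_1^4\colon\Sigma^8\Sph/2\to\Sph/2$ of mod $2$ Adams filtration $4$ that induces
an isomorphism in $K$-theory \cite{Ada66b,DM81}. By \cite[\S12]{Ada66b}, the
elements
\begin{equation}\label{eq:adams}
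qA^ji\in\pi_{8j-1}\Sph\quad(j\geq1),\qquad
\bar\eta A^ji\,\eta^e\in\pi_{8j+1+e}\Sph\quad(j\geq0,\ 0\leq e\leq 2)
\end{equation}
are nonzero.

\begin{prop}\label{prop:spheres}
There is an integer $m_0\geq1$ with the following property. For all $m\geq m_0$ and
$n\geq1$, there are $t\leq n$ and a stably essential map $S^{m+t}\to S^m$ that is a
composite of $a(n)$ ghosts between pointed finite complexes.
\end{prop}
\begin{proof}
Let $\bar H$ be the fiber of $\Sph\to H\Fp_2$, and put
$T_s=\Sph/2\wedge\bar H^{\wedge s}$. Then $T_{s+1}$ is the fiber of
$T_s\to H\Fp_2\wedge T_s$. The spectrum
$H\Z\wedge T_s\simeq H\Fp_2\wedge\bar H^{\wedge s}$ is an $H\Fp_2$-module, so any
map from $T_s$ to it factors through $H\Fp_2\wedge T_s$. Hence $T_{s+1}\to T_s$ is
a ghost. Since $A$ lifts to $T_4$, it is a composite of four ghosts.

Any ghost $Y'\to Y$ with $Y'$ finite factors through a ghost from $Y'$ to a finite
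spectrum, because $Y$ is a filtered colimit of finite spectra and the nullhomotopy
exists at a finite stage. Applying this three times, we can take the three
intermediate spectra in the factorization of $A$ to be finite.

The maps $\eta$ and $\bar\eta$ are ghosts for reasons of degree. So the elements
\eqref{eq:adams} are composites of $4j$ and of $4j+1+e$ ghosts, respectively. In
each case the number of ghosts is $a(t)$, where $t$ is the stem.

All of these factorizations are made from suspensions of finitely many maps
between finite spectra. Choose $m_0$ so large that the $(m_0-1)$-fold suspensions
of these maps come from maps of finite complexes. Finally, let $t$ be the largest
integer $\leq n$ that is congruent to $1$, $2$, $3$ or $7$ modulo $8$, so that
$a(t)=a(n)$.
\end{proof}

\begin{cor}\label{cor:lower}
Let $m\geq m_0$ and $n\geq1$. Suppose that a simplicial group $G$ is weakly
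equivalent, as a space, to $\Omega^\infty\Sigma^m\tau_{\leq n}\Sph$ or to
$\Omega\tau_{\leq m+n+1}S^{m+1}$. Then $G^{(a(n))}\neq1$. In particular,
$\gamma_{2^{a(n)}}G\neq1$.
\end{cor}
\begin{proof}
In both cases, the map of Proposition~\ref{prop:spheres} remains essential after
composition with the bottom class $S^m\to G$. By Lemma~\ref{lem:ghost}, this
composite lifts to $G^{(a(n))}$.
\end{proof}

\subsection{Splitting the unit}

Let $\Ext^{s,t}$ denote the cohomology of the mod $p$ Steenrod algebra. We use the
following vanishing theorems \cite{Ada66a,Liu63}; see also
\cite[Theorem 3.4.5]{Rav86}.
\begin{itemize}
\item For $p=2$, we have $\Ext^{s,t}=0$ when $0<t-s<2s-\varepsilon$, where
$\varepsilon=1,1,2,3$ for $s\equiv0,1,2,3\pmod4$. Equivalently, $\Ext^{s,t}=0$
when $t-s>0$ and $s>a(t-s)$.
\item For $p$ odd, we have $\Ext^{s,t}=0$ when $0<t-s<(2p-2)s-2$.
\end{itemize}

\begin{lem}\label{lem:null}
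If $c=2^{a(n)}$, then the composite $J_c\to\Sph\to\tau_{\leq n}\Sph$ is null.
\end{lem}
\begin{proof}
Write $a=a(n)$. Fix a prime $p$, and let $j$ be the least integer with $p^j>c$. We
first check that
\begin{equation}\label{eq:vanish}
\Ext^{s,t}=0\qquad\text{for } s\geq j \text{ and } 1\leq t-s\leq n .
\end{equation}
For $p=2$ we have $j=a+1$, and this is Adams's theorem. For $p$ odd and $a\geq4$,
we have $j>a/\log_2p$, and so by \eqref{eq:a}
\[
(2p-2)j>\frac{4a}{\log_23}>\frac{5a}2\geq2a+2\geq n+2 .
\]
If $a\leq3$, then $n\leq6$. The only odd-primary class with $1\leq t-s\leq6$ is the
one detecting $\alpha_1$, with $p=3$, $s=1$ and $t-s=3$. When $n\geq3$ we have
$j=2$ at that prime. This proves \eqref{eq:vanish}.

Let $\Sph^{\langle j\rangle}$ be the $j$th stage of the minimal Adams resolution of
$\Sph^\wedge_p$. The homotopy groups of the layers of this resolution are the
groups $\Ext^{s,t}$. So \eqref{eq:vanish} and the convergence of the resolution
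give $\pi_i\Sph^{\langle j\rangle}=0$ for $1\leq i\leq n$.

Since $c\geq p^{j-1}$, we have $\gamma_{c+1}F\subseteq D_{p^{j-1}+1}F$. By
Theorem~\ref{thm:six}, the map $J_c\to\Sph$ therefore factors through $j$ maps
that are zero in mod $p$ cohomology. Hence $J_c\to\Sph^\wedge_p$ lifts to
$\Sph^{\langle j\rangle}$. As $J_c$ is $1$-connective, it lifts further to
$\tau_{\geq1}\Sph^{\langle j\rangle}$, which is $(n+1)$-connective.

Finally, $J_c\to\tau_{\leq n}\Sph$ lifts uniquely to
$\tau_{\geq1}\tau_{\leq n}\Sph$. This spectrum has finitely many homotopy groups,
all finite, so it is the product of its $p$-completions. We have just shown that
each component of the lift is null.
\end{proof}

\begin{thm}\label{thm:ring}
If $c\geq 2^{a(n)}$, there is a map of associative ring spectra
$N_c\to\tau_{\leq n}\Sph$.
\end{thm}
\begin{proof}
Write $a=a(n)$. There is a ring map $N_c\to N_{2^a}$, so we may assume $c=2^a$. By
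Lemma~\ref{lem:null} and \eqref{eq:cofiber}, the unit of $\tau_{\leq n}\Sph$
extends to a map of spectra $f\colon N_c\to\tau_{\leq n}\Sph$.

Let $T$ be the free associative ring spectrum on the spectrum $N_c$ under $\Sph$.
Then $f$ and the identity of $N_c$ extend to ring maps
\[
N_c\xleftarrow{\ \mu\ }T\longrightarrow\tau_{\leq n}\Sph .
\]
The James filtration of $T$ has $T_0=\Sph$, $T_1=N_c$ and
$T_i/T_{i-1}\simeq(\Sigma J_c)^{\wedge i}$. Since $\Sigma J_c$ is
$(a+2)$-connective, the cofiber of $N_c\to T$ is $(2a+4)$-connective. The map $\mu$
is a retraction of this inclusion, so it is an isomorphism on $\pi_i$ for
$i\leq2a+2$.

By \eqref{eq:a} we have $n\leq2a$, and therefore $\tau_{\leq n}\mu$ is an
equivalence of ring spectra. The required map is
$N_c\to\tau_{\leq n}N_c\simeq\tau_{\leq n}T\to\tau_{\leq n}\Sph$.
\end{proof}

\subsection{Models of stable types}

\begin{thm}\label{thm:stable}
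For $n\geq0$ and $c\geq1$, the following are equivalent.
\begin{enumerate}
\item The forgetful functor $\Pic^n(\Nil_c)\to\Sp^n_0$ has a section.
\item Every stable $n$-type has an $\Nil_c$-model.
\item The spectrum $\tau_{\leq n}\Sph$ has an $\Nil_c$-model.
\item $c\geq2^{a(n)}$.
\end{enumerate}
The same holds with $\Sol_\ell$ in place of $\Nil_c$ and the inequality
$\ell\geq a(n)+1$ in \textup{(4)}.
\end{thm}
\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear. The implication
$(3)\Rightarrow(4)$ is vacuous for $n=0$, and for $n\geq1$ it is
Corollary~\ref{cor:lower} applied to the term $G_{m_0}$ of a model.

Assume (4). Every stable $n$-type is canonically a module over
$\tau_{\leq n}\Sph$. Restriction along the ring map of Theorem~\ref{thm:ring}
makes it an $N_c$-module, functorially and without changing the underlying
spectrum. Theorem~\ref{thm:schwede} then gives (1). The solvable case follows in
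the same way, since $\Nil_{2^{a(n)}}\subseteq\Sol_{a(n)+1}$.
\end{proof}

For the next result we need one more classical computation
\cite{Schl66,Cur71}. The spectrum $(\gamma_rF/\gamma_{r+1}F)^s$ is $2$-locally
trivial unless $r$ is a power of $2$. For $r=2^j$ with $j\geq1$, its $j$th homotopy
group is $\Z/2$, generated by $\lambda_1^j$.

\begin{thm}\label{thm:shh}
The forgetful functor $\Pic^n(\Nil_c)\to\Sp^n_0$ is an equivalence if and only if
$c\geq2^{\max(a(n),\,n-1)}$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:schwede}, the source is the $\infty$-category of connective
$n$-truncated modules over $\tau_{\leq n}N_c$. So the functor is an equivalence if
$u\colon\tau_{\leq n}\Sph\to\tau_{\leq n}N_c$ is one. The converse also holds,
because $u$ is the unit of the free--forgetful adjunction at $\tau_{\leq n}\Sph$.
Put $k=\lfloor\log_2c\rfloor$.

Suppose that $k\geq n-1$ and $k\geq a(n)$. Then $J_c$ is $n$-connective, so $u$ is
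surjective on homotopy groups. It is injective by Theorem~\ref{thm:ring}.

Conversely, suppose that $u$ is an equivalence. Then $k\geq a(n)$ by
Theorem~\ref{thm:stable}, and $\pi_iJ_c=0$ for $i<n$ by \eqref{eq:cofiber}. It
remains to show that $\pi_{k+1}J_c\neq0$, for then $k+1\geq n$. Put $r=2^{k+1}$.
Since $J_r$ is $(k+2)$-connective, $\pi_{k+1}J_c\cong\pi_{k+1}(J_c/J_r)$. The only
power of $2$ between $c+1$ and $r$ is $r$ itself, so $J_c/J_r$ is $2$-locally
equivalent to $(\gamma_rF/\gamma_{r+1}F)^s$. Its $(k+1)$st homotopy group is
therefore nonzero.
\end{proof}

Note that $a(n)=n$ for $n\leq3$, while $a(n)\leq n-1$ for $n\geq4$. This gives the
form of the theorem stated in the introduction.

\subsection{Application to Picard 2-categories}

Let $\mathcal D$ be a strict Picard $2$-category. Its $K$-theory spectrum
$K\mathcal D$ is a stable $2$-type. The Postnikov data $k_0$ and $k_1i_1$ correspond
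to multiplication by $\eta$ on $\pi_0$ and on $\pi_1$. In \cite[\S3]{GJOS17} they
are expressed through the symmetry and the interchange cells of $\mathcal D$.

\begin{cor}\label{cor:picard}
The homotopy theory of Picard $2$-categories is equivalent to $\Pic^2(\Nil_4)$. If
$\mathcal D$ is a strict Picard $2$-category for which
\[
\pi_0K\mathcal D\xrightarrow{\ k_0\ }\pi_1K\mathcal D
\xrightarrow{\ k_1i_1\ }\pi_2K\mathcal D
\]
is nonzero, then $K\mathcal D$ has no metabelian model, and hence no model of
class $3$.
\end{cor}
\begin{proof}
The first claim combines Theorem~\ref{thm:shh} with the $2$-dimensional Stable
Homotopy Hypothesis \cite{GJO19}. For the second, $\eta^2\colon S^{m+2}\to S^m$ is
a composite of two ghosts when $m\geq 2$. By Lemma~\ref{lem:ghost}, it acts as zero
on $\pi_m$ of any metabelian simplicial group.
\end{proof}

\begin{rmk}
The objects of $\Pic^2(\Nil_4)$ have strict inverses, but they are not presented
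as permutative Gray-monoids. The comparison with Picard $2$-categories passes
through $K$-theory.
\end{rmk}

\section{Models of simply connected types}\label{sec:unstable}

The map from an $n$-type to its $m$-truncation has fibers in the stable range when
$n\leq2m$. So a simply connected $n$-type can be built in about $\log_2n$ steps, to
each of which Theorem~\ref{thm:stable} applies. Each step produces an extension of
nilpotent groups, which need not itself be nilpotent. The following theorem
repairs this. It is proved in Section~\ref{sec:poly}, which does not depend on the
present section or the previous one.

\begin{thm}\label{thm:poly}
Let $G$ be a reduced simplicial group that is degreewise free in the variety
$\Nil_b\Nil_c$. Then $\gamma_rG$ is $\bigl(\frac r{bc}-1\bigr)$-connective.
\end{thm}

\begin{cor}\label{cor:poly}
A simply connected $n$-type that has an $\Nil_b\Nil_c$-model has an
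$\Nil_{(n+1)bc}$-model.
\end{cor}
\begin{proof}
Choose a model $G$ that is reduced and degreewise free in $\Nil_b\Nil_c$, and put
$r=(n+1)bc$. Then $\gamma_rG$ is $n$-connective, so $G\to G/\gamma_rG$ is an
isomorphism on $\pi_i$ for $i\leq n-1$. The $n$-coskeleton of $G/\gamma_rG$ has
these homotopy groups and no others, and it is the required model.
\end{proof}

\begin{prop}\label{prop:step}
Let $2\leq m<n\leq2m$, and put $b=2^{a(n-m-1)}$. Let $X$ be a simply connected
$n$-type whose $m$-truncation has a $\V$-model. Then $X$ has an $\Nil_b\V$-model.
\end{prop}
\begin{proof}
Write $\tau_{\leq m}X\simeq BQ$ with $Q$ a simplicial $\V$-group. The fibers of
$X\to BQ$ form a functor $\Phi$ from $BQ$ to $m$-connected $n$-types. Let $S\Phi$
be its unreduced suspension, and put $E=\tau_{\leq n+1}S\Phi$. The two poles give
two sections of $E$, and we use the south pole as the basepoint. By the
Freudenthal theorem, the natural map from $\Phi$ to the space of paths in $S\Phi$
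between the poles is $(2m+1)$-connected. Since $n\leq2m$, the functor $\Phi$ is
equivalent to the space of paths between the poles in $E$.

The values of $E$ have homotopy groups in degrees $m+2,\dots,n+1$, which lie in
the stable range. Thus $E\simeq\Omega^\infty\Sigma^{m+2}Z$ for the functor
\[
Z=\Sigma^{-m-2}\tau_{\leq n+1}\Sigma^\infty E\colon BQ\longrightarrow\Sp_0^{n-m-1}.
\]
By Theorem~\ref{thm:stable}(1), $E$ lifts to a functor $BQ\to\cG(\Nil_b)$. By
\cite[Proposition 4.2.4.4]{Lur09}, this lift is represented by a simplicial
$\Nil_b$-group $K$ on which $Q$ acts by automorphisms. The north pole is a homotopy
fixed point of this action. After replacing $K$ by the equivalent $Q$-group
$\Map(EQ,K)$, we may assume that it is a strictly fixed vertex $z$.

Let $T\subseteq K^{\Delta^1}$ consist of the paths from $1$ to $z$. Then $Q$ acts on
$T$, and $X\simeq T_{hQ}$. Since $K$ is connected, $T$ has a vertex $t$. The loop
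group $\Omega K$ acts on $T$ by pointwise multiplication, transitively in each
degree. So $H=\Omega K\rtimes Q$ acts on $T$, and $T\cong H/H_t$, where $H_t$ is the
stabilizer of $t$. It follows that $X$ is the homotopy pullback of
\[
BQ\longrightarrow BH\longleftarrow BH_t .
\]
As $X$ is connected, it is the classifying space of the homotopy pullback of
simplicial groups $G=Q\times_HH^{\Delta^1}\times_HH_t$. In each degree $G$ is a
subgroup of a product of terms of $H$, and these lie in $\Nil_b\V$.
\end{proof}

\begin{thm}\label{thm:unstable}
There is a constant $\kappa$ such that, for all $n\geq2$,
\[
2^{\,n/2-\kappa}\leq c(n)\leq 2^{\,n/2}(2n+2)^{\log_2 n},
\qquad
\tfrac n2-\kappa\leq \ell(n)\leq \tfrac n2+2\log_2 n .
\]
\end{thm}
\begin{proof}
For $n\geq m_0+2$, apply Corollary~\ref{cor:lower} to a model of
$\tau_{\leq n}S^{m_0+1}$. It gives $\ell(n)>a(n-m_0-1)$ and
$c(n)\geq2^{a(n-m_0-1)}$. By \eqref{eq:a}, the lower bounds hold with
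$\kappa=(m_0+1)/2$. They are trivial for smaller $n$.

A simply connected $2$-type is an Eilenberg--Mac\,Lane space, so
$c(2)=\ell(2)=1$. For $n\geq3$, put $m=\lceil n/2\rceil$. By \eqref{eq:a} we have
$a(n-m-1)\leq(n-m)/2+1$. Proposition~\ref{prop:step} and
Corollary~\ref{cor:poly} give
\[
c(n)\leq(2n+2)\,2^{(n-m)/2}\,c(m),
\qquad
\ell(n)\leq\ell(m)+\tfrac{n-m}2+2 .
\]
The iteration $n\mapsto\lceil n/2\rceil$ reaches $2$ in fewer than $\log_2n$ steps,
and the differences $n-m$ add up to $n-2$. The upper bounds follow.
\end{proof}

The theorem also locates the end of the filtration in Curtis's spectral sequence.
Let $GX$ denote the Kan loop group of a reduced simplicial set $X$.

\begin{cor}
If $X$ is simply connected and $r>2^{\,n/2}(2n+2)^{\log_2n}$, then
\[
\pi_{n-1}(\gamma_rGX)\longrightarrow\pi_{n-1}(GX)=\pi_nX
\]
is zero. For a fixed sphere $X$ and infinitely many $n$, this map is nonzero for
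some $r\geq2^{\,n/2-\kappa}$.
\end{cor}
\begin{proof}
Since $GX$ is cofibrant, $X\to\tau_{\leq n}X$ is represented by a homomorphism
from $GX$ to a model of class $c(n)$. This homomorphism kills $\gamma_rGX$ and is
an isomorphism on $\pi_{n-1}$. For the second claim, take $X=S^{m_0+1}$ and apply
Lemma~\ref{lem:ghost} to the maps of Proposition~\ref{prop:spheres}.
\end{proof}

\section{The lower central series of a polynilpotent group}\label{sec:poly}

This section proves Theorem~\ref{thm:poly}. We estimate the connectivity of powers
of an augmentation ideal, transfer the estimate to a relation module, and then
pass to Lie powers of that module.

Two of the steps compare ranks, in order to show that a natural surjection is
injective. In both we may assume that the free groups involved are finitely
generated, since all of the constructions commute with filtered colimits.

\subsection{Augmentation ideals}

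Write $I(Q)$ for the augmentation ideal of $\Z[Q]$. If $Q$ is free in $\Nil_c$,
then the Lie ring $\gr Q$ associated to its lower central series is a free abelian
group. The natural map from its enveloping algebra,
\begin{equation}\label{eq:pbw}
U(\gr Q)\longrightarrow\bigoplus_{e\geq0}I(Q)^e/I(Q)^{e+1},
\end{equation}
is an isomorphism. Indeed, it is surjective, it is a rational isomorphism by
\cite{Qui68}, and its source is torsion-free by the Poincar\'e--Birkhoff--Witt
theorem.

We also use Quillen's convergence theorem \cite[Theorem 6.12]{Qui70} in the
following case. If $A$ is a reduced, degreewise free simplicial abelian group,
then $I(A)^j$ is $j$-connective. The same is then true of
$\Sym^jA=I(A)^j/I(A)^{j+1}$.

\begin{lem}\label{lem:ideal}
Let $Q$ be a reduced simplicial group that is degreewise free in $\Nil_c$. Then
$I(Q)^e$ is $(e/c)$-connective.
\end{lem}
\begin{proof}
The case $c=1$ is Quillen's theorem, and we use induction on $c$. Put
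$A=\gamma_cQ$ and $\bar Q=Q/A$. Then $A$ is central, reduced and degreewise free
abelian, and $\bar Q$ is degreewise free in $\Nil_{c-1}$. Let $\fa=I(A)\Z[Q]$, so
that $\fa\subseteq I(Q)^c$. Since $\Z[Q]$ is degreewise free over $\Z[A]$, the ideal
$\fa^j=I(A)^j\otimes_{\Z[A]}\Z[Q]$ is $j$-connective, and
\[
\fa^j/\fa^{j+1}\cong\Sym^jA\otimes\Z[\bar Q].
\]

Put $h=\lceil e/c\rceil$, so that $\fa^h\subseteq I(Q)^e$. For $0\leq j<h$ there are
natural surjections
\[
\Sym^jA\otimes\Z[\bar Q]/I(\bar Q)^{e-cj}
\longrightarrow
\bigl(\fa^j+I(Q)^e\bigr)\big/\bigl(\fa^{j+1}+I(Q)^e\bigr).
\]
By \eqref{eq:pbw} and the Poincar\'e--Birkhoff--Witt theorem, their sources are
free abelian, with total rank equal to the rank of $\Z[Q]/I(Q)^e$. Their targets
are the quotients of a filtration of $\Z[Q]/I(Q)^e$. So all of these surjections
are isomorphisms.

It follows that $I(Q)^e/\fa^h$ has a finite filtration with quotients
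$\Sym^jA\otimes I(\bar Q)^{e-cj}$. By induction and the K\"unneth theorem, the
connectivity of such a quotient is at least $j+(e-cj)/c=e/c$. Since $\fa^h$ is
$h$-connective, the lemma follows.
\end{proof}

\subsection{The relation module}

\begin{notn}\label{notn:relation}
Let $F$ now denote a free group, and put $V=F_{\ab}$ and $R=\gamma_{c+1}F$. The
corresponding free group of $\Nil_b\Nil_c$ is $G=F/\gamma_{b+1}R$. Put
\[
K=\gamma_{c+1}G,\qquad Q=G/K,\qquad M=K_{\ab}=R_{\ab},\qquad
P=\Z[Q]\otimes_{\Z[G]}I(G).
\]
Let $M_w\subseteq M$ be the image of $K\cap\gamma_wG$. All of these are functors of
$G$. Finally, let $\fr=\bigoplus_{w>c}L_w(V)$, and let $W=\fr/[\fr,\fr]$, graded by
the weight $w$.
\end{notn}

Since $\gamma_{b+1}R\subseteq[R,R]$, we have $P=\Z[Q]\otimes_{\Z[F]}I(F)$. This is a
free $\Z[Q]$-module. With $U=U(\gr Q)$ and $U^+$ its augmentation ideal, the Magnus
sequence and its Lie analogue are
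\begin{equation}\label{eq:magnus}
0\to M\to P\to I(Q)\to0,
\qquad
0\to W\to U\otimes V\to U^+\to0 .
\end{equation}
Both are exact by Shapiro's lemma, which identifies the kernels with $H_1(R)$ and
$H_1(\fr)$. In particular, $W$ is free abelian.

\begin{lem}\label{lem:relation}
For $w\geq1$, we have $M_w/M_{w+1}\cong W_w$, and there is a natural exact sequence
\[
0\to M_w\to I(Q)^{w-1}P\to I(Q)^w\to0 .
\]
\end{lem}
\begin{proof}
The right-hand map is surjective. Call its kernel $M'_w$. If $y\in\gamma_wF$, then
$y-1\in I(F)^w$, and so $M_w\subseteq M'_w$. By \eqref{eq:pbw} and
\eqref{eq:magnus}, the quotient $M'_w/M'_{w+1}$ is the kernel $W_w$ of
$U_{w-1}\otimes V\to U_w$.

The surjection $\fr_w\to M_w/M_{w+1}$ kills $[\fr,\fr]_w$, and the composite
\[
W_w\twoheadrightarrow M_w/M_{w+1}\longrightarrow M'_w/M'_{w+1}=W_w
\]
is the identity. So both maps are isomorphisms. Since $M_1=M'_1=M$, induction on
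$w$ gives $M_w=M'_w$.
\end{proof}

Let $L_i(M)_{\geq r}\subseteq L_i(M)$ be the span of the brackets of elements of
$M_{w_1},\dots,M_{w_i}$ with $w_1+\dots+w_i\geq r$.

\begin{lem}\label{lem:layers}
For $r>c$, the group $\gamma_rG$ has a natural finite filtration whose quotients
are $L_i(M)_{\geq r}$ for $1\leq i\leq b$.
\end{lem}
\begin{proof}
Lift a homogeneous basis of $W$ to $\fr$. The resulting map $L(W)\to\fr$ is
surjective, by induction on the weight. It is rationally injective by the
Shirshov--Witt theorem \cite[Chapter 2]{Reu93}, and $L(W)$ is torsion-free. So it
is an isomorphism.

Put $\bar R=R/\gamma_rF$. For each $i\geq1$, taking commutators gives a surjection
\begin{equation}\label{eq:surj}
L_i(M)/L_i(M)_{\geq r}\longrightarrow\gamma_i\bar R/\gamma_{i+1}\bar R .
\end{equation}
By Lemma~\ref{lem:relation}, its source is isomorphic to the part of $L_i(W)$ of
weight less than $r$, which is free abelian. The sum of these ranks over all $i$
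is the rank of $\bigoplus_{c<w<r}L_w(V)$. This is the Hirsch length of $\bar R$,
which is also the sum of the ranks of the targets. Hence every map \eqref{eq:surj}
is an isomorphism.

Now $\gamma_rG$ is the kernel of the surjection
\[
K=R/\gamma_{b+1}R\longrightarrow\bar R/\gamma_{b+1}\bar R .
\]
Filter it by its intersections with the subgroups $\gamma_iK$. The $i$th quotient
is the kernel of $\gamma_iK/\gamma_{i+1}K\to\gamma_i\bar R/\gamma_{i+1}\bar R$.
Since $R$ is free, $\gamma_iK/\gamma_{i+1}K=L_i(M)$ for $i\leq b$. So this kernel is
$L_i(M)_{\geq r}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poly}}

There is nothing to prove if $r\leq c$, so let $r>c$. Apply the constructions of
Notation~\ref{notn:relation} degreewise to $G$.

The simplicial module $P$ is reduced and degreewise free over $\Z[Q]$. By
Lemma~\ref{lem:ideal}, the connectivity of
$I(Q)^{w-1}P=I(Q)^{w-1}\otimes_{\Z[Q]}P$ is at least $(w-1)/c+1\geq w/c$, and
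$I(Q)^w$ is also $(w/c)$-connective. Lemma~\ref{lem:relation} now shows that $M_w$
is $(w/c-1)$-connective. The same then holds for $M_w/M_{w+1}$.

Put $E_w=M_w/M_{w+1}$ for $w<r$, and put $E_r=M_r$. These are the quotients of a
finite filtration of $M$. They are degreewise free abelian, so the filtration
splits in each degree. Therefore $L_i(M)_{\geq r}$ has a finite filtration whose
quotients are sums of multihomogeneous components of
\[
L_i(E_1\oplus\dots\oplus E_r)
\]
of total weight at least $r$, where $E_w$ has weight $w$.

Let $i\leq b$. Each such component involves some $E_w$ with $w\geq r/b$, and as a
functor of $E_w$ it takes $0$ to $0$. Now $E_w$ is simplicially homotopy equivalent
to a degreewise free simplicial abelian group that vanishes in degrees below
$w/c-1$. Functors applied degreewise preserve simplicial homotopies. So the
component is $(w/c-1)$-connective, and $w/c-1\geq r/(bc)-1$.

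Thus $L_i(M)_{\geq r}$ is $\bigl(\frac r{bc}-1\bigr)$-connective for every
$i\leq b$. By Lemma~\ref{lem:layers}, so is $\gamma_rG$. \qed

\end{document}
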